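# Sarnak's conjecture for morphic sequences and linearly recurrent subshifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lemańczyk and Müllner proved that primitive substitutions of constant length are orthogonal to all bounded aperiodic multiplicative functions. We prove this for every primitive substitution, and more generally for every linearly recurrent subshift, uniformly in the starting point. We also prove Sarnak's conjecture, with ordinary averages, for all morphic sequences.

## 1. Results

A function $u:\mathbb N\to\mathbb C$ is *aperiodic* if it has mean zero on every arithmetic progression.

A *substitution* $\zeta$ maps the letters of a finite alphabet to nonempty words. Its subshift $Y_\zeta$ consists of the two-sided sequences all of whose subwords occur in some $\zeta^n(c)$. A sequence is *morphic* if it is a letter-to-letter image of a fixed point $\zeta^\infty(c)$. Allowing erasing morphisms gives the same class [1, Ch. 7].

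A subshift is *linearly recurrent* if, for some $C$, each of its words of length $n$ occurs in each of its words of length $Cn$. Primitive substitution subshifts are linearly recurrent [6].

### Previous results

* Müllner [16] proved that automatic sequences are orthogonal to the Möbius function $\mu$. Lemańczyk and Müllner [14] replaced $\mu$ by any bounded aperiodic multiplicative function, for primitive substitutions of constant length. They asked whether the convergence is uniform in the starting point.
* For non-constant length, Möbius orthogonality was known for special families [4, 5, 8] and for discrete spectrum [11]. Drmota, Müllner and Spiegelhofer [5] call the general morphic case "wide open".
* With logarithmic averages, Frantzikinakis and Host [9] proved Möbius orthogonality for zero entropy systems with countably many ergodic measures.
* A 2026 preprint of OpenAI [17] proves the ordinary two-point Chowla and corrected Elliott conjectures. By a standard spectral argument, this gives Möbius orthogonality when all invariant measures have singular spectrum. That argument does not cover Lebesgue components, which substitutions can have. Nor does it cover aperiodic functions that fail to be uniformly nonpretentious. We do not use [17].

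### New results

**Theorem A.** *Let $(Y,T)$ be a linearly recurrent subshift, for instance that of any primitive substitution. For every $f\in C(Y)$ and every bounded aperiodic multiplicative $u$,*
$$\lim_{N\to\infty}\ \sup_{y\in Y}\Big|\frac1N\sum_{n\le N}f(T^ny)u(n)\Big|=0.\tag{1}$$

**Theorem B.** *Let $\zeta$ be any substitution. Let $u$ be bounded and multiplicative, and suppose that for every $d\ge1$,*
$$\lim_{H\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|\frac1H\sum_{0\le h<H}u(n+dh)\Big|=0.\tag{2}$$
*Then (1) holds on $Y_\zeta$, and $u$ is orthogonal to every morphic sequence. In particular, every morphic sequence is orthogonal to the Möbius and Liouville functions.*

Those two functions satisfy (2) by the short exponential sum estimates of Matomäki, Radziwiłł and Tao [15], applied at the frequencies $j/d$.

Both theorems follow from the next one. Systems with *bounded towers* are defined in §2. We write $\mathcal K$ for the Kronecker factor, and $\mathcal K_{\rm rat}$ for the factor generated by eigenfunctions whose eigenvalues are roots of unity.

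**Theorem C.** *Let $T$ be a homeomorphism of a compact metric space $Y$ with finitely many ergodic measures $\nu_i$. Suppose each is periodic or is a factor of a system with bounded towers. For $f\in C(Y)$ and bounded multiplicative $u$,*
$$\limsup_{N\to\infty}\sup_y\Big|\frac1N\sum_{n\le N}f(T^ny)u(n)\Big|\ll\|u\|_\infty^2\sum_i\big\|\mathbb E_{\nu_i}(f|\mathcal K_{\rm rat})\big\|_2 .$$

Following Kátai [12] and Bourgain–Sarnak–Ziegler [2], we study joinings of $T^p$ and $T^q$. Instead of classifying them, we show that their correlations are small for most primes $p,q$ of comparable size, by treating $p/q$ as a generic real dilation (§§3–4). This controls functions whose frequencies are not identified by multiplication by $p$. Sections 5 and 6 deal with the remaining functions.

## 2. Towers

Write $e(t)=e^{2\pi it}$, and let $|t|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$. Unmarked norms are $L^2$ norms. Put $Tg=g\circ T$, and define the spectral measure by $\langle T^ng,g\rangle=\int e(n\alpha)\,d\sigma_g(\alpha)$. Put
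$$W_L(\omega)=\frac1L\sum_{0\le j<L}e(j\omega),\qquad\text{so that}\quad |W_L(\omega)|\le\frac1{2L|\omega|_{\mathbb T}}.$$

An invertible ergodic system $(X,\nu,T)$ on a standard probability space has **bounded towers** if the following holds. For each level $k\ge0$ there are finitely many disjoint Rokhlin towers
$$X_{k,a}=\bigsqcup_{0\le i<h_{k,a}}T^iB_{k,a}.$$
With $X_k=\bigcup_aX_{k,a}$, $H_k=\min_ah_{k,a}$ and some constant $C_0$:

* **(T1)** $X_k\subset X_{k+1}$. Each tower of level $k+1$ is a stack, in a fixed order, of copies of level-$k$ towers and floors outside $X_k$. It contains at least two copies of each level-$k$ tower.
* **(T2)** $h_{k,a}\le C_0H_k$, $H_{k+1}\le C_0H_k$ and $\nu(X_{k,a})\ge1/C_0$.
* **(T3)** $\sum_k\nu(X\setminus X_k)<\infty$, and the floors separate points modulo a null set.
* **(T4)** Let $\mathcal R_k$ be the set of distances between two copies of the same level-$k$ tower inside a tower of level $k+1$. Almost every return time to a base $B_{k,a}$ lies in the group generated by $\mathcal R_k$.

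Fix such a system for §§2–6. Implied constants may depend on it. Note that $H_{k+1}\ge2H_k$.

Call a prime $p$ *regular* if $T^p$ is ergodic, and *singular* otherwise. By (T4), a regular prime cannot divide every element of any $\mathcal R_k$.

A *$k$-tile* is an orbit segment running from the base to the top of a level-$k$ tower. A *$k$-function* is constant on level-$k$ floors and vanishes off $X_k$. It is then a $K$-function for every $K\ge k$. Its level-$K$ *words* $w_a$ list its values on the floors of $X_{K,a}$, and are extended by zero to $\mathbb Z$. The orthogonal projections $E_k$ onto the $k$-functions converge strongly to the identity.

Part (b) below is a standard type of estimate for twisted sums; compare [3].

**Lemma 1.** *There is $c>0$ such that, if $g$ is a $k$-function with $|g|\le1$ and level-$K$ words $w_a$, then:*

*(a) $h_{K,a}^{-1}\sum_iw_a(i)=\int g+O(e^{-c(K-k)})+o_{k\to\infty}(1)$.*

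*(b) For all $\beta$ and all choices of $t_j\in\mathcal R_j$,*
$$h_{K,a}^{-1}\Big|\sum_iw_a(i)e(-i\beta)\Big|\le\exp\Big(-c\sum_{j=k}^{K-2}|\beta t_j|_{\mathbb T}^2\Big).$$

*(c) Let $\eta>0$, and let $p$ be $1$ or a regular prime. There are $n$ and $\kappa>0$ such that the following holds for large $K$. If $g,g'$ are $(K-n)$-functions bounded by $1$, with level-$K$ words $w_a,w'_a$, then for all $a,i_0$ and $|s|\le\kappa H_K$,*
$$\Big|\frac p{h_{K,a}}\sum_{i\equiv i_0\ (p)}w_a(i+s)\overline{w'_a(i)}-\langle T^sg,g'\rangle\Big|\le\eta .$$

*Proof.* (a) Up to $O(\nu(X\setminus X_j))$, the means at level $j+1$ are convex combinations of those at level $j$, with weights bounded below. So their oscillation contracts geometrically, up to summable errors. Also, $\int g$ is within $O(\nu(X\setminus X_K))$ of their convex hull.

(b) Let $S_j$ be the maximum over $a$ of the left side at level $j$. It is nonincreasing. Every word of level $j+2$ contains two equal level-$j$ words at distance $t_j$, occupying a proportion $\gg1$. Hence $S_{j+2}\le(1-c'|\beta t_j|_{\mathbb T}^2)S_j$.

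(c) Except within distance $|s|$ of the ends of $(K-n)$-tiles, $T^sg\cdot\overline{g'}$ agrees with a $(K-n)$-function. Apply (a) to this function, and apply (b) with $\beta=1/p,\dots,(p-1)/p$ and $p\nmid t_j$. Choose $n$ large and then $\kappa$ small. ∎

Let $\mathcal V^\theta_{k,m}$ be the space of $(k+m)$-functions that vanish off $X_k$ and restrict on each $k$-tile to a multiple of $i\mapsto e(i\theta)$. Its dimension is $O_m(1)$.

**Lemma 2.** *(a) A unit vector $\chi\in\mathcal V^\theta_{k,m}$ satisfies $\|\chi\|_\infty\ll_m1$ and*
$$\sigma_\chi\{|\alpha-\theta|_{\mathbb T}>\Lambda/H_k\}\ll_m1/\Lambda .$$

*(b) For $G\in L^2$, scalar or Hilbert space valued,*
$$\operatorname{dist}(G,\mathcal V^\theta_{k,m})^2\ll\|G-E_{k+m}G\|^2+\|1_{X\setminus X_k}G\|^2+\int\min(1,H_k|\alpha-\theta|_{\mathbb T})^2\,d\sigma_G .$$

*Proof.* (a) The first bound follows from (T2). It gives $\|T^n\chi-e(n\theta)\chi\|^2\ll_mn/H_k$. Average this over $0\le n<H_k/\Lambda$.

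(b) Let $Q$ project, on each $k$-tile, onto the multiples of $e(i\theta)$, and let it vanish off $X_k$. Then $QE_{k+m}G\in\mathcal V^\theta_{k,m}$. Writing a variance as a mean of squared differences gives
$$\|1_{X_k}(G-QG)\|^2\le H_k^{-1}\sum_{|n|<C_0H_k}\|T^nG-e(n\theta)G\|^2,$$
which proves the claim. ∎

## 3. Independence of slowly varying functions

Let $\mathcal P$ be the set of primes in $(P,2P]$, and let $\mathbb E_q$ be the average over $\mathcal P$. By the prime number theorem, uniformly for $p\in\mathcal P$ and intervals $I$,
$$\mathbb E_q1_I(p/q)\ll|I|+o_{P\to\infty}(1).\tag{3}$$

A *$(p,q)$-joining* is a $T^p\times T^q$-invariant probability measure $\rho$ with both marginals $\nu$. Put $\langle g,g'\rangle_\rho=\int g(x)\overline{g'(y)}\,d\rho$.

In the phrase "for large $P$ and large $k$", the threshold for $k$ may depend on $P$. In §§3–6, $o(1)$ refers to the level tending to infinity with the other parameters fixed.

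**Proposition 3.** *Fix $\varepsilon>0$ and $m$. For large $P$, large $k$ and each $p\in\mathcal P$, all but $\varepsilon|\mathcal P|$ primes $q\in\mathcal P$ satisfy*
$$\Big|\langle A,A'\rangle_\rho-\int A\int\overline{A'}\Big|\le\varepsilon$$
*for every $(p,q)$-joining $\rho$ and all $A,A'\in\mathcal V^0_{k,m}$ bounded by $1$.*

*Proof.* The space is spanned by $O_m(1)$ indicators of disjoint sets, so it suffices to treat one pair $A,A'$. Subtracting a multiple of $1_{X_k}$ and rescaling, we may assume $\int A=0$, at a cost of $o(1)$.

Put $A_x(t)=A(T^{\lfloor t\rfloor}x)$, and regard words as step functions. For $r=p/q$ and $q\mid N$,
$$\langle A,A'\rangle_\rho=\int\frac1N\int_0^NA_x(rt)\overline{A'_y(t)}\,dt\,d\rho+O(P/H_k).\tag{4}$$
We shall bound the main term, as $N\to\infty$, by functions $C_k(r)$ that do not depend on $\rho$. They will be uniformly bounded and equicontinuous on $[1/2,2]$, with arbitrarily small integral. Then (3) and Markov's inequality finish the proof.

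We use a small $\eta>0$ and levels $k+m<k_1<k_2<k_3<k_4$, with $k_i-k$ independent of $k$. Expand each level-$k_2$ word of $A$ in a Fourier series on $[0,h_a)$, where $h_a=h_{k_2,a}$. Let $S_a$ be the sum of the terms with coefficient at least $\eta$ in modulus, and let $U_a$ be the remainder. This gives $A_x=S_x+U_x$.

*The part $S$.* It involves $O(\eta^{-2})$ frequencies $\xi$, and each satisfies $|\xi|\asymp_{\eta,m}1/H_k$ once $k_2-k$ is large. The upper bound holds because the word has variation $O(h_a/H_k)$. For the lower bound, Lemma 1(a) shows that $A$ has mean less than $\eta/2$ on the tiles of some level $k+O_{\eta,m}(1)$.

Let $w'_b$ be the level-$k_1$ words of $A'$. Cut the interval corresponding to each $k_2$-tile of $x$ along the $k_1$-tiles of $y$. The contribution of $S$ to (4) is then at most
$$\sum_\xi\Big(\max_b\frac1{h_{k_1,b}}\Big|\int w'_b(t)e(-r\xi t)\,dt\Big|+O(H_{k_1}/H_{k_2})\Big).$$
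By Plancherel, its integral in $r$ is
$$O_{\eta,m}\big((H_k/H_{k_1})^{1/2}+H_{k_1}/H_{k_2}\big).\tag{5}$$

*The part $U$.* The Fourier coefficients of $U_a$ have $\ell^4$ norm at most $\eta^{1/2}$. Hölder's inequality against the sinc kernel gives $\|\widehat{U_a}\|_{L^\infty(\mathbb R)}\ll\eta^{1/2}h_a$. Also, $U_x$ has mean square $O(1)$ on intervals of length $\gg H_{k_2}$. Define
$$\Theta(v)=\sum_a\int_{B_{k_2,a}}\Big|\int_0^{h_a}U_a(t)\overline{U_x(t+v)}\,dt\Big|\,d\nu(x).$$
By Plancherel, $\Theta$ has mean $O(\eta^{1/2})$ on every interval of length at least $H_{k_2}$. It is Lipschitz with constant $O_{\eta,m}(1/H_k)$.

Put $R=H_{k_4}/H_{k_3}$. Fix a level-$k_4$ tower and a level-$k_3$ tower of height $h$. Let $t_i$ be the $O(R)$ starting heights of copies of the latter in the former. If the big tower starts in $y$ at time $s$, these copies contribute an integral whose squared modulus is, by Cauchy–Schwarz, at most
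$$h\sum_{i,j}\Big|\int_0^hU_x(r(s+t_i+t))\overline{U_x(r(s+t_j+t))}\,dt\Big|.$$

The diagonal integrals are $O(h)$. For $i\ne j$, cut $r(s+t_i+[0,h])$ along the $k_2$-tiles of $x$. The two end pieces contribute $O(H_{k_2})$. For fixed $i$, these intervals are disjoint as $s$ varies. So, after summing over $s\le N$ and integrating over $\rho$, the complete tiles contribute $O(N\Theta(r(t_j-t_i)))$.

There are $O(N/H_{k_4})$ values of $s$. A second use of Cauchy–Schwarz bounds the square of the contribution of this pair of towers to (4) by a constant times
$$\frac1R+\frac{H_{k_2}}{H_{k_3}}+\frac1R\sum_{i\ne j}\Theta(r(t_j-t_i)).$$
Its integral in $r$ is
$$O\big(R^{-1}+H_{k_2}/H_{k_3}+R\eta^{1/2}\big).\tag{6}$$

There are $O(1)$ pairs of towers. Choose, in order, $k_4-k_3$, $\eta$, $k_1-k$, $k_2-k_1$ and $k_3-k_2$, so that (5) and (6) are small. With these fixed, both displayed majorants are bounded and Lipschitz in $r$, uniformly in $k$. ∎

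## 4. Twisted functions

We first show that two twisted functions can correlate only through one very short arc of frequencies.

**Proposition 4.** *Fix $\varepsilon>0$ and $m$. For large $P$, large $k$ and each $p\in\mathcal P$, all but $\varepsilon|\mathcal P|$ primes $q\in\mathcal P$ have the following property. For all $\theta,\theta'$ there is an arc $J$ of length at most $\varepsilon/H_{k+m}$ such that*
$$|\langle\chi,\chi'\rangle_\rho|^2\le\varepsilon+\sigma_\chi(J)$$
*for all $(p,q)$-joinings $\rho$ and unit vectors $\chi\in\mathcal V^\theta_{k,m}$, $\chi'\in\mathcal V^{\theta'}_{k,m}$.*

*Proof.* Put $\eta=\varepsilon/10$. By Lemma 2(a), there are arcs $I,I'$ about $\theta,\theta'$, of length $O_{\eta,m}(1/H_k)$, carrying all but $\eta$ of $\sigma_\chi,\sigma_{\chi'}$. Let $n$ be a large constant, chosen below, and put $L=\lfloor H_{k+m+2n}/P\rfloor$.

For $|s|\le2PL$ and large $l$, the function $T^s\chi\cdot\bar\chi$ is within $O_{m,n}(2^{-l})+o(1)$ in $L^1$ of an element of $\mathcal V^0_{k-l,2l}$ bounded by $O_m(1)$. To see this, set it to zero off $X_{k-l}$, and on each $(k-l)$-tile whose translate by $s$ meets an end of a $k$-tile or leaves the ambient $(k+l)$-tile. The same holds for $\chi'$.

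So Proposition 3 gives, outside a set of $\varepsilon|\mathcal P|/2$ primes $q$ depending only on $p$ and $k$,
$$|\langle\chi,\chi'\rangle_\rho|^2\le\Big\|\frac1L\sum_{j<L}T^{pj}\chi\otimes\overline{T^{qj}\chi'}\Big\|^2_{L^2(\rho)}\le\eta+\iint|W_L(p\alpha-q\alpha')|^2\,d\sigma_\chi\,d\sigma_{\chi'} .$$
This is at most $4\eta+(\sigma_\chi\times\sigma_{\chi'})(\Omega)$, where
$$\Omega=\{(\alpha,\alpha')\in I\times I':|p\alpha-q\alpha'|_{\mathbb T}\le1/(\eta L)\}.$$
For large $k$, every section of $\Omega$ has diameter at most $2/(\eta PL)$.

Fix $t_j\in\mathcal R_j$ and put $N(\alpha)=\sum_{j=k+m}^{k+m+n-2}|\alpha t_j|_{\mathbb T}^2$. With $R=\lfloor\eta PL/10\rfloor$, Lemma 1(b) gives
$$\sigma_\chi\Big\{\beta:|\beta-\alpha|_{\mathbb T}\le\frac2{\eta PL}\Big\}\ll\Big\|\frac1R\sum_{j<R}e(-j\alpha)T^j\chi\Big\|^2\ll_m\big(e^{-cN(\alpha)}+2^{-n}/\eta\big)^2 .$$
For large $n$ this is at most $\eta$ whenever $N(\alpha)>D$, where $D=D(\eta,m)$ does not depend on $n$. The same holds for $\chi'$. By Fubini, we may therefore replace $\Omega$, at a cost of $2\eta$, by
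$$\Omega_0=\{(\alpha,\alpha')\in\Omega:N(\alpha),N(\alpha')\le D\}.$$
It remains to show that, for most $q$, the first projection of $\Omega_0$ has diameter at most $\varepsilon/H_{k+m}$. Constants may now depend on $\varepsilon,m$, but not on $n$.

Suppose the diameter is larger. Subtracting two points of $\Omega_0$ gives real numbers $\xi,\xi'$ in
$$\mathcal N=\{\xi:|\xi|\le C/H_{k+m},\ N(\xi)\le4D\},$$
with $|\xi|>\varepsilon/H_{k+m}$ and $|p\xi-q\xi'|\le2/(\eta L)$. Hence $p/q=\xi'/\xi+O(2^{-n})$.

We cover $\mathcal N$ by the Erdős–Kahane argument. Let $n_j$ be the integer nearest to $\xi t_j$. The first $n_j$ has $O(1)$ possible values. Since $t_{j+1}/t_j\ll1$, each $n_j$ leaves $O(1)$ possibilities for $n_{j+1}$. It leaves only one if $|\xi t_j|_{\mathbb T}$ and $|\xi t_{j+1}|_{\mathbb T}$ are both below a small constant, and this fails for only $O(D)$ indices. Thus $\mathcal N$ is covered by $n^{O(1)}$ intervals of length $O(2^{-n}/H_{k+m})$.

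So $p/q$ lies in a union of $n^{O(1)}$ intervals of length $O(2^{-n})$, which does not depend on $\theta,\theta'$. Choose $n$ large and apply (3). ∎

Next we remove the exceptional arc. The function $\chi\otimes\bar\chi$ involves pairs of frequencies, and we examine each pair at the scale of its separation. At that scale the two frequencies cannot both lie in $J$.

**Proposition 5.** *Fix $\varepsilon>0$ and $m$. For large $P$ and large $K$, the following holds. Let $p\in\mathcal P$ and $\chi\in\mathcal V^\theta_{K,m}$. For each $q\in\mathcal P$, let $\rho_q$ be a $(p,q)$-joining and let $\chi_q\in\mathcal V^{\theta_q}_{K,m}$ have norm at most $1$. Then*
$$\mathbb E_q|\langle\chi,\chi_q\rangle_{\rho_q}|^2\le\varepsilon\|\chi\|^2+\|\mathbb E(\chi|\mathcal K)\|^2 .$$

*Proof.* Assume $\|\chi\|=1$. We choose $M$ large, then $l$ large, then $\eta$ small, and finally $P$ and $K$. Constants may depend on $m$.

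*Step 1: decomposition.* Let $F=\chi\otimes\bar\chi$. Identify the functions generated from $F$ by the two shifts with multipliers in $L^2(\sigma_\chi\times\sigma_\chi)$, so that $T^i\chi\otimes\overline{T^j\chi}$ corresponds to $e(i\alpha-j\alpha')$. For $L=1,2,4,\dots$ and $\omega\in[0,1)$, define $F_L$ and $F_{L,\omega}$ by the multipliers
$$(W_L-W_{2L})(p\alpha-p\alpha')\quad\text{and}\quad\sqrt L\,W_L(p\alpha-\omega)\,(W_L-W_{2L})(p\alpha-p\alpha').$$
Define $F',F'_L,F'_{L,\omega}$ in the same way from $\chi_q$ and $q$.

We have $|W_L-W_{2L}|^2=|W_L|^2-|W_{2L}|^2$. So the invariance of $\rho_q$ gives, with inner products taken in $\rho_q\otimes\rho_q$,
$$|\langle\chi,\chi_q\rangle_{\rho_q}|^2=\langle F_\infty,F'_\infty\rangle+\sum_L\langle F_L,F'_L\rangle,\qquad\langle F_L,F'_L\rangle=\int_0^1\langle F_{L,\omega},F'_{L,\omega}\rangle\,d\omega.\tag{7}$$
Here $F_\infty$ is the $T^p\times T^p$-invariant part of $F$. Only atoms of $\sigma_\chi$ contribute to it, so $\|F_\infty\|\le\|\mathbb E(\chi|\mathcal K)\|^2$. Also, $\sum_L\|F_L\|^2=\sum_L\int\|F_{L,\omega}\|^2d\omega\le1$.

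Call $(L,\omega,\alpha,\alpha')$ *typical* if
$$|\alpha-\theta|_{\mathbb T},\ |\alpha'-\theta|_{\mathbb T}\le\frac M{H_K},\qquad\frac1M\le L|p\alpha-p\alpha'|_{\mathbb T}\le M,\qquad L|p\alpha-\omega|_{\mathbb T}\le M .$$
Atypical quadruples contribute $O(1/M)$ to $\sum_L\int\|F_{L,\omega}\|^2d\omega$. This follows from Lemma 2(a) and the bound $|W_L-W_{2L}|(t)\ll\min(L|t|_{\mathbb T},1/(L|t|_{\mathbb T}))$.

No quadruple is typical when $PL<H_K/(4M^2)$. Discard these $L$, at a cost of $O(M^{-1/2})$ in (7). For each remaining $(L,\omega)$, there is a point $\beta=\beta(L,\omega)$ such that typical quadruples satisfy
$$|\alpha-\beta|_{\mathbb T},\ |\alpha'-\beta|_{\mathbb T}\ll\frac M{PL},\qquad|\alpha-\alpha'|_{\mathbb T}\ge\frac1{2MPL}.\tag{8}$$

*Step 2: no concentration on small sets.* We claim that if $\nu(Q_L)\le\kappa$ for all $L$, then
$$\sum_L\|1_{Q_L\times X}F_L\|^2\ll\kappa^{1/2}+o(1).\tag{9}$$

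Let $A_R$ be the average of $(T\times T)^j$ over $0\le j<R$, and put $\Delta_R=A_R-A_{2R}$. Since $\|A_pF-F\|=o(1)$, we may replace $F_L$ by $\Delta_RF$, where $R=pL$.

For $i\ge K+m$, let $M_i$ average along $T\times T$ over the $i$-tile of the first coordinate, counting points off $X_i$ as singleton tiles. These are decreasing conditional expectations. Put
$$D_i=M_iF-M_{i+1}F,\qquad d_i=\|D_i\|,\qquad D_*=F-M_{K+m}F.$$
Then $\sum d_i^2\le1$. The limit of $M_iF$ is invariant, so $\Delta_RF=\Delta_RD_*+\sum_i\Delta_RD_i$.

Write $[G](x)=\|G(x,\cdot)\|$. The function $[D_i]$ is an $(i+1)$-function which is constant on $i$-tiles. By (T2), it is $O(d_i)$ on $X_i$, and its mean on each $(i+1)$-tile is $O(d_i)$. We have the following bounds.

* If $H_i\le R$, then $[\Delta_RD_i]\ll d_iH_i/R$, because $D_i$ sums to zero on each $(i+1)$-tile.
* If $H_i>R$, then $[\Delta_R(1_{X_i\times X}D_i)]\ll d_i$. This function vanishes except near ends of $i$-tiles, so its support has measure $O(R/H_i)$.
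* The remaining pieces $1_{(X\setminus X_i)\times X}D_i$, for $H_i>R$, are bounded and have disjoint supports. Their sum has squared norm $O(\nu(X\setminus X_{i(R)}))$, where $i(R)\ge K+m$ is the least such index. By (T3), these squared norms sum over $L$ to $o(1)$.
* The function $\Delta_RD_*$ is $O(\min(1,H_K/R))$, and its support has measure $O(R/H_K)$.

Apart from the third item, the norm of $1_{Q_L\times X}\Delta_RF$ is therefore
$$\ll\kappa^{1/4}\Big(\min\Big(\frac{H_K}R,\frac R{H_K}\Big)^{1/4}+\sum_i\min\Big(\frac{H_i}R,\frac R{H_i}\Big)^{1/4}d_i\Big).$$
Both $H_i$ and $R$ run through lacunary sequences, so Schur's test gives (9). By symmetry, (9) also holds for $X\times Q_L$.

*Step 3: projection.* Define $k=k(L)$ by $H_{k+l}\le PL<H_{k+l+1}$. Then $k\to\infty$ with $K$, uniformly in the remaining $L$. Also, $k+2l\ge K+m$ when $l$ is large. Let $\tilde F_{L,\omega}$ be the projection of $F_{L,\omega}$ onto $\mathcal V\otimes\overline{\mathcal V}$, where $\mathcal V=\mathcal V^\beta_{k,2l}$.

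Let $Q_L$ be the union of $X\setminus X_k$ and the top $6PL$ floors of the towers of level $k+2l$. Then $\nu(Q_L)\ll2^{-l}+o(1)$. Off $Q_L$, the function $F_{L,\omega}$ depends on either variable only through its floor of level $k+2l$. Moreover, $\int|F_{L,\omega}|^2d\omega$ is an average of translates of $|F_L|^2$.

Apply Lemma 2(b) in each variable, together with (8) and (9). For large $l$ this gives
$$\sum_L\int\|F_{L,\omega}-\tilde F_{L,\omega}\|^2d\omega\ll M^{-1}+M^24^{-l}+2^{-l/2}+o(1)\ll M^{-1}.\tag{10}$$
The same holds for $F'$, with the same $k$ and a space $\mathcal V'=\mathcal V^{\beta'}_{k,2l}$.

*Step 4: conclusion.* Apply Proposition 4 at level $k(L)$ with parameters $\eta$ and $2l$. Since $F$ does not depend on $q$, the exceptional pairs $(q,L)$ contribute on average at most
$$\Big(\mathbb E_q\sum_{L\text{ exceptional for }q}\|F_L\|^2\Big)^{1/2}\le\eta^{1/2}.$$

For the other pairs, let $V:\mathcal V\to\mathcal V'$ represent the form $\langle\cdot,\cdot\rangle_{\rho_q}$. Proposition 4 says that $V^*V\le\eta+\Pi_J$ as quadratic forms on $\mathcal V$, where $\Pi_J$ is the spectral projection of $T$. Taking tensor squares gives
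$$|\langle\tilde F_{L,\omega},\tilde F'_{L,\omega}\rangle|\le\big(\sqrt{3\eta}\,\|\tilde F_{L,\omega}\|+\|(\Pi_J\otimes\overline{\Pi_J})\tilde F_{L,\omega}\|\big)\|\tilde F'_{L,\omega}\| .$$
If $\eta<1/(2M)$, then (8) shows that $J\times J$ contains no typical pair of frequencies. By (10) and Cauchy–Schwarz, these terms total $O(\eta^{1/2}+M^{-1/2})$. Substituting in (7) proves the proposition. ∎

Call $g\in L^2$ *$p$-injective* if $\sigma_g$ is carried by a Borel set on which $\alpha\mapsto p\alpha$ is injective.

**Proposition 6.** *Fix $\varepsilon>0$, and let $P$ be large and $p\in\mathcal P$. For each $q\in\mathcal P$, let $\rho_q$ be a $(p,q)$-joining and let $g_q$ be $q$-injective with $\|g_q\|\le1$. If $\mathbb E(g_p|\mathcal K)=0$, then $\mathbb E_q|\langle g_p,g_q\rangle_{\rho_q}|\le\varepsilon$.*

*Proof.* Choose $M$ large and then $l$ large. Take $P$ large enough for Proposition 5 with parameters $1/M$ and $2l$. Let $L\to\infty$, define $k$ by $H_{k+l}\le PL<H_{k+l+1}$, and put
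$$G_{q,\omega}=L^{-1/2}\sum_{j<L}e(-j\omega)T^{qj}g_q .$$
Then $\langle g_p,g_q\rangle_{\rho_q}=\int\langle G_{p,\omega},G_{q,\omega}\rangle_{\rho_q}d\omega$.

Let $\psi$ be a nonconstant eigenfunction whose eigenvalue is a $q$th root of unity. Injectivity gives $\sigma_{\psi g_q}\perp\sigma_{g_q}$, and so $\int\psi|g_q|^2=0$. Hence, by the ergodic theorem,
$$\int|G_{q,\omega}|^2d\omega=\frac1L\sum_{j<L}T^{qj}|g_q|^2\longrightarrow\|g_q\|^2\quad\text{in }L^1.\tag{11}$$

Choose a compact set carrying all but $1/M$ of $\sigma_{g_q}$, on which multiplication by $q$ is injective. For large $L$, its points with $|q\alpha-\omega|_{\mathbb T}\le M/L$ lie within $O(M/(PL))$ of one point $\beta(q,\omega)$. Let $\tilde G_{q,\omega}$ be the projection of $G_{q,\omega}$ onto $\mathcal V^{\beta(q,\omega)}_{k,2l}$.

Apply Lemma 2(b) as in Step 3, with (11) in place of (9). In its first term, replace $g_q$ by $E_kg_q$, at a cost of $o(1)$. We obtain
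$$\int\|G_{q,\omega}-\tilde G_{q,\omega}\|^2d\omega\ll M^{-1}+M^24^{-l}+2^{-l}+o(1)\ll M^{-1}.$$
Also, $\|\mathbb E(\tilde G_{p,\omega}|\mathcal K)\|\le\|G_{p,\omega}-\tilde G_{p,\omega}\|$. Proposition 5 and Cauchy–Schwarz now bound the required average by $O(M^{-1/2})$. ∎

## 5. Relatively weakly mixing functions

We use the following facts from Furstenberg–Zimmer theory [10, Chs. 3 and 9]. The factor $\mathcal K$ is an ergodic rotation $z\mapsto z+z_0$ of a compact abelian group $Z$. Its maximal isometric extension $\mathcal D$ in $X$ has the form $Z\times_\varphi G/G_0$, with $G$ compact and $Z\times_\varphi G$ ergodic. If $f$ is bounded and $\mathbb E(f|\mathcal D)=0$, then the ergodic averages of $f\otimes\bar f$ tend to zero almost everywhere on the relative product $X\times_{\mathcal K}X$.

**Proposition 7.** *Fix $\varepsilon>0$, and let $P$ be large and $p\in\mathcal P$ regular. If $|f|\le1$ and $\mathbb E(f|\mathcal D)=0$, then $\mathbb E_q|\langle f,f\rangle_{\rho_q}|\le\varepsilon$ for any $(p,q)$-joinings $\rho_q$.*

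*Proof.* Choose $\delta$ small and then $\eta$ small. Take $P$ large enough for Proposition 5 with parameters $\eta$ and $0$. We may ignore $q=p$. Take $n$ and $\kappa\le\delta^2$ from Lemma 1(c), and let $K\to\infty$.

Write $H=H_K$ and $h_a=h_{K,a}$, and let $\tau$ be the height in the level-$K$ towers. Let $w_a$ be the words of $E_{K-n}f$. Put
$$d\sigma_a=h_a^{-1}\Big|\sum_iw_a(i)e(-i\theta)\Big|^2d\theta\ \text{ on }[0,1),\qquad\gamma_a(v)=h_a^{-1}\sum_iw_a(i+v)\overline{w_a(i)}.$$
Thus $\gamma_a(v)=\int e(v\theta)\,d\sigma_a$.

*Step 1: reduction to offsets.* On $X_{K,a}\times X_{K,b}$, put $s=q\tau(x)-p\tau(y)$. The pairs of heights $(i,j)$ with given $(a,b,s)$ form a progression $\ell$ of step $(p,q)$. By invariance, the corresponding pairs of floors have equal $\rho_q$-measure. So the conditional mean of $w_a(i)\overline{w_b(j)}$ is $c(s)/|\ell|$, where
$$c(s)=\sum_{(i,j)\in\ell}w_a(i)\overline{w_b(j)}.$$

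Partition $X_K\times X_K$ according to $a$, $b$, $s\bmod pq$ and $\lfloor s/(\kappa qH)\rfloor$. Together with the complement, this gives a partition $\mathcal C_q$ whose number of cells is bounded independently of $K$.

Within a cell, $|\ell|$ varies by $O(\kappa H/P)$. Discard the cells containing a progression with $|\ell|<\delta H/P$. On them, $\tau(x)$ or $\tau(y)$ is $O(\delta H)$, so their total measure is $O(\delta)$. On each other cell, $|\ell|$ is constant up to a factor $1+O(\delta)$. Therefore
$$|\langle f,f\rangle_{\rho_q}|\ll\delta+o(1)+\frac P{\delta H}\sum_C\rho_q(C)\,|\mathbb E(c(s)|C)| .$$

In a cell $C$, the residues $j\bmod q$ and $i\equiv i_0\bmod p$ are fixed. Let $s,s'$ be independent samples from $C$. Cauchy–Schwarz in $j$, followed by Lemma 1(c), gives
$$\begin{aligned}|\mathbb E(c(s)|C)|^2&\ll\frac HP\,\mathbb E_{s,s'}\sum_{i\equiv i_0\ (p)}w_a\Big(i+\frac{s-s'}q\Big)\overline{w_a(i)}\\&\ll\frac{H^2}{P^2}\Big(\eta+\int|\mathbb E(e(\theta s/q)|C)|^2d\sigma_a(\theta)\Big).\end{aligned}$$
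Put $\phi_{a,q,\theta}=1_{X_{K,a}\times X_K}e(\theta s/q)$ and $\psi_{a,q,\theta}=\mathbb E_{\rho_q}(\phi_{a,q,\theta}|\mathcal C_q)$. We have shown that
$$\mathbb E_q|\langle f,f\rangle_{\rho_q}|\ll\delta+o(1)+\delta^{-1}\Big(\eta+\sum_a\int\mathbb E_q\|\psi_{a,q,\theta}\|^2d\sigma_a\Big)^{1/2}.\tag{12}$$

*Step 2: differences of frequencies.* Fix $a$. Partition $[0,1)$ into $R$ Borel sets on each of which all the $\psi_{a,q,\theta}$ vary by at most $\eta$ in sup norm. We can bound $R$ independently of $K$.

Let $\Omega$ be one of these sets, with $\sigma_a(\Omega)>0$, and let $\mathbb E_\Omega$ be the $\sigma_a$-average over it. For $\theta_0\in\Omega$,
$$\|\psi_{a,q,\theta_0}\|\le\eta+\|\mathbb E_\Omega\,\phi_{a,q,\theta}\|_{L^2(\rho_q)}.$$
Put $\chi_\xi=1_{X_{K,a}}e(\xi\tau)\in\mathcal V^\xi_{K,0}$. The square of the last norm equals
$$\mathbb E_{\theta,\theta'\in\Omega}\big\langle\chi_{\theta-\theta'},\ 1_{X_K}e((\theta-\theta')p\tau/q)\big\rangle_{\rho_q}.$$
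By Proposition 5, its average over $q$ is at most $\eta^{1/2}+\mathbb E_{\theta,\theta'\in\Omega}\|\mathbb E(\chi_{\theta-\theta'}|\mathcal K)\|$. Summing over $\Omega$ and using Cauchy–Schwarz, we get
$$\int\mathbb E_q\|\psi_{a,q,\theta}\|^2d\sigma_a\ll\eta^{1/2}+(RI_a)^{1/2},$$
where
$$I_a=\iint\|\mathbb E(\chi_{\theta-\theta'}|\mathcal K)\|^2d\sigma_a\,d\sigma_a=\int_{X\times_{\mathcal K}X}1_{X_{K,a}\times X_{K,a}}\,|\gamma_a(\tau(x)-\tau(x'))|^2 .$$

For $x,x'\in X_{K,a}$, the number $\gamma_a(\tau(x)-\tau(x'))$ is $h_a^{-1}$ times an ergodic sum of $E_{K-n}f\otimes\overline{E_{K-n}f}$ over a subinterval of $[-h_a,h_a]$. Replacing $E_{K-n}f$ by $f$ costs $o(1)$ in $L^1$. The pointwise ergodic theorem then gives $I_a\to0$. So (12) is $O(\delta+\eta^{1/4}/\delta)+o(1)$. ∎

## 6. The isometric extension

Call a bounded function $g$ *rigid* if $\liminf_{s\to\infty}\|T^sg-g\|=0$.

**Lemma 8.** *A rigid function is $p$-injective for every regular prime $p$.*

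*Proof.* Given a large $s$, let $k$ be least with $H_k\ge s$. Choose $t\in\mathcal R_k$ with $p\nmid t$. Let $A$ be the union of the floors of the lower of two tower copies at distance $t$. Then $\|1_A(T^tg-g)\|\le2\|g-E_kg\|$.

Every $(k+2)$-tile has length $O(s)$ and contains $s$ consecutive points of $A$. So $X_{k+2}$ is covered by the sets $T^{js}A$ with $j=O(1)$. It follows that
$$\|T^tg-g\|\ll\|T^sg-g\|+o(1).$$
Thus there are $t_n$, none divisible by $p$, with $e(t_n\alpha)\to1$ for $\sigma_g$-almost every $\alpha$. The set of such $\alpha$ is a Borel subgroup of $\mathbb T$ with no element of order $p$. ∎

The next lemma uses a pigeonhole argument familiar from centralizers of finite rank systems; compare [13].

**Lemma 9.** *Let $|g|\le1$. Suppose that for all $\eta>0$ and $N$ there is an $N$-fold self-joining of $T$ under which, almost surely:*

* *the coordinates $x_i$ lie on distinct orbits;*
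* *$|g(x_j)-g_{ij}(x_i)|\le\eta$ for all $i,j$, for some functions $g_{ij}$ bounded by $1$.*

*Then $g$ is rigid.*

*Proof.* Take $n$ and $\kappa\le\eta$ from Lemma 1(c) with $p=1$, and take $N>2C_0^2/\kappa$. Fix any $S$. As $K\to\infty$, the following hold with probability tending to one.

* All $x_i$ lie in $X_K$.
* On their $K$-tiles, $g$ and the $g_{ij}$ differ in mean by at most $\eta$ from their images under $E_{K-n}$.
* Two coordinates in the same tower have heights differing by more than $S$. This uses (T3) and the distinctness of the orbits.

By pigeonhole, some $x_i,x_j$ lie in the same tower with height difference $s$, where $S<|s|\le\kappa H_K$. In that tower, the words $w,w'$ of $E_{K-n}g$ and $E_{K-n}g_{ij}$ satisfy $\sum_t|w(t+s)-w'(t)|^2\ll\eta H_K$. Expanding the square and using Lemma 1(c) gives $\|T^sg-g_{ij}\|^2\ll\eta$.

As $S$ is arbitrary, one pair $(i,j)$ occurs for infinitely many $s$. Differences of these values of $s$ show that $\liminf_{s\to\infty}\|T^sg-g\|^2\ll\eta$. ∎

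By the Peter–Weyl theorem, $L^2(\mathcal D)\ominus L^2(\mathcal K)$ is spanned by functions
$$g=\psi(z)\langle\mathbf f,v'\rangle,\qquad\mathbf f(z,\gamma G_0)=\pi(\gamma)v.\tag{13}$$
Here $\psi$ is a character of $Z$, $\pi$ is a nontrivial irreducible representation of $G$, and $v,v'$ are unit vectors with $v$ fixed by $G_0$. We have $\mathbf f\circ T=\Phi(z)\mathbf f$, where $\Phi=\pi\circ\varphi$.

The use of roots in the next proof is adapted from [7, 14].

**Proposition 10.** *A function $g$ as in (13) is either rigid, or satisfies $\langle g,g\rangle_\rho=0$ for all sufficiently large distinct regular primes $p,q$ and all $(p,q)$-joinings $\rho$.*

*Proof.* An *intertwiner* of unitary cocycles $\Phi_1,\Phi_2$ is a measurable matrix function satisfying
$$D(z+z_0)=\Phi_1(z)D(z)\Phi_2(z)^{-1}.$$
It has constant norm. Write $\Phi_1\sim\Phi_2$ if a unitary intertwiner exists.

Every self-intertwiner $D$ of $\Phi$ is a constant scalar. Indeed, $\pi(\gamma)^{-1}D(z)\pi(\gamma)$ is invariant on the ergodic system $Z\times_\varphi G$, and Schur's lemma applies.

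Let $\Sigma=\{c\in Z:\Phi(\cdot+c)\sim\Phi\}$. This is a group containing $z_0$.

*Case 1: $\pi(G)$ or $\Sigma/\mathbb Zz_0$ is infinite.* If $\pi(G)$ is infinite, so is the orbit of $v$. Then the conditional measures of $\nu$ over $Z$ are nonatomic, and we take $c_i=0$ for all $i$. Otherwise, take $c_i\in\Sigma$ distinct modulo $\mathbb Zz_0$. In both cases, let $D_i$ be a unitary intertwiner of $\Phi,\Phi(\cdot+c_i)$.

Choose $z$ uniformly, and choose points $x_i$ above $z+c_i$, independently given $z$. They almost surely lie on distinct orbits. The unit vectors $v_i=D_i(z)\mathbf f(x_i)$ are all multiplied by $\Phi(z)$ under the dynamics, so their mutual distances are invariant.

By compactness of the sphere, some $N$ of the $v_i$ are pairwise within $\eta$ with positive probability. Condition on this invariant event. By ergodicity, the marginals remain $\nu$. Lemma 9 now applies with
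$$g_{ij}(x_i)=\psi(z+c_j)\langle D_j(z)^{-1}v_i,v'\rangle,$$
so $g$ is rigid.

*Case 2: both groups are finite.* If $Z$ is finite, then $g$ belongs to a finite factor, hence to $\mathcal K$, and so $g=0$. We may therefore assume that $z_0$ has infinite order. Let $p\ne q$ be regular primes dividing neither $|\pi(G)|$ nor $|\Sigma/\mathbb Zz_0|$. Regularity gives $pZ=qZ=Z$. Write $\Phi^{(q)}(z)=\Phi(z+(q-1)z_0)\cdots\Phi(z)$.

*Claim.* Let $\Phi_1,\Phi_2$ be translates of $\Phi$. Every intertwiner of the cocycles $\Phi_1^{(q)}(qz),\Phi_2^{(q)}(qz)$ has the form $D_0(qz)$, where $D_0$ intertwines $\Phi_1,\Phi_2$. The same holds with $p$.

To prove the claim, take $b$ with $qb=z_0$ and define
$$(\mathcal L_bD)(z+b)=\Phi_1(qz)D(z)\Phi_2(qz)^{-1}.$$
The intertwiners in question are the fixed points of $\mathcal L_b^q$. They are sums of eigenvectors, $\mathcal L_bD=\lambda D$, with $\lambda^q=1$.

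Let $D\ne0$ be such an eigenvector. For a generic linear form $\ell$, the function $Q(z)=\prod_{A,A'\in\pi(G)}\ell(AD(z)A')$ is nonzero almost everywhere. It satisfies $\lambda^{|\pi(G)|^2}Q(z+b)=Q(z)$. So some character of $Z$ takes the value $\lambda^{-|\pi(G)|^2}$ at $b$. This character equals $1$ at $qb=z_0$, so it is trivial. Hence $\lambda=1$.

Thus every intertwiner is fixed by every $\mathcal L_b$. Comparing different choices of $b$ shows that it is invariant under the kernel of $z\mapsto qz$. The claim follows.

Now suppose that $\langle g,g\rangle_\rho\ne0$. We may take $\rho$ ergodic. Its projection to $Z\times Z$ is then the law of $(pz,qz+c)$, with $z$ uniform and $c$ fixed. This pair determines $z$. Put
$$\Psi(z)=\Phi^{(p)}(pz),\qquad\Psi'(z)=\Phi^{(q)}(qz+c).$$
The matrix $C(z)=\mathbb E_\rho(\mathbf f(x)\mathbf f(y)^*|z)$ is a nonzero intertwiner of $\Psi,\Psi'$. By the claim, $CC^*$ is a constant scalar. So $\Psi\sim\Psi'$.

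Choose $b$ with $pb=z_0$. The function $\Phi(pz)$ shows that $\Psi(\cdot+b)\sim\Psi$. Hence $\Psi'(\cdot+b)\sim\Psi'$, and the claim gives $qb\in\Sigma$. But $qb$ has order exactly $p$ modulo $\mathbb Zz_0$, since $z_0$ has infinite order. This contradicts the choice of $p$. ∎

## 7. Proof of Theorem C

For any ergodic system and bounded $f$, put
$$\Gamma_P(f)=\sup\big\|\mathbb E_p\,c_pf(x_p)\big\|_{L^2(\lambda)}.$$
The supremum is over $|c_p|\le1$, and over $\prod_pT^p$-invariant probability measures $\lambda$ on $X^{\mathcal P}$ whose $p$th marginal is an ergodic component of $(\nu,T^p)$. Define the seminorm
$$\Gamma(f)=\limsup_{J\to\infty}\frac1{\log J}\sum_{j\le J}\frac{\Gamma_{2^j}(f)}j .$$

**Step 1: $\Gamma(f)\le\|f\|_2$ in every ergodic system.** Let $\delta_p$ be the largest deviation from $\|f\|_2^2$ of the mean of $|f|^2$ on a component of $T^p$. For different $p$, the spaces of mean-zero $T^p$-invariant functions are orthogonal. Hence $\sum_p\delta_p^2/p<\infty$, which means that
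$$\sum_j\frac1j\,\mathbb E_{2^j<p\le2^{j+1}}\delta_p^2<\infty.$$
Since $\Gamma_P(f)\le\|f\|_2+(\mathbb E_p\delta_p^2)^{1/4}$, the assertion follows.

**Step 2: with bounded towers, $\Gamma(f)\le\|\mathbb E(f|\mathcal K_{\rm rat})\|_2$.** By Step 1, it suffices to prove $\Gamma_P(f)\to0$ for three kinds of functions bounded by $1$:

* eigenfunctions whose eigenvalue is not a root of unity;
* functions as in (13);
* functions with $\mathbb E(f|\mathcal D)=0$.

Let $\lambda_{pq}$ be the pair marginals of $\lambda$. For the first kind, invariance gives $\langle f,f\rangle_{\lambda_{pq}}=0$ when $p\ne q$.

For the other two kinds, split the sum over $p$ into regular and singular primes, and expand the square of each part. For pairs of regular primes, use Proposition 7, or else Proposition 10 with Lemma 8 and Proposition 6. In these applications, omitted primes are given zero functions or product joinings.

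For a singular prime $p$, let $X^{(p)}$ be the set of measure $1/p$ carrying the $p$th marginal. Let $V_p$ be the $p$th root of the operator $T^p$ defined by $e(\omega)\mapsto e(\omega/p)$, for $0\le\omega<1$. Put
$$g_p=\sum_{0\le i<p}T^{-i}V_p^i(f1_{X^{(p)}}).$$
Then $\|g_p\|\le1$, $\mathbb E(g_p|\mathcal K)=0$ and $Tg_p=V_pg_p$. So $\sigma_{g_p}$ is carried by $[0,1/p)$, and $g_p$ is $p$-injective.

For singular $p,q$, the measure
$$\rho=\int_0^1(T^{\lfloor pt\rfloor}\times T^{\lfloor qt\rfloor})_*\lambda_{pq}\,dt$$
is a $(p,q)$-joining. On functions of the respective coordinates in $L^2(\lambda_{pq})$, both $V_p^{\lfloor pt\rfloor}$ and $V_q^{\lfloor qt\rfloor}$ are within $O(1/P)$ of the same unitary function $e(t\omega)$ of $T^p\times T^q$. Hence
$$\langle g_p,g_q\rangle_\rho=\langle f,f\rangle_{\lambda_{pq}}+O(1/P),$$
and Proposition 6 applies again.

The inequality of Step 2 passes to factors, because joinings lift. For periodic systems it is Step 1.

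**Step 3: Kátai's argument.** Let $\mathcal L=\sum_{2<p\le2^{J+1}}1/p\sim\log J$. The Turán–Kubilius inequality gives, for large $N$ and uniformly in $y$,
$$\frac1N\sum_{n\le N}f(T^ny)u(n)=\frac1{\mathcal LN}\sum_{2<p\le2^{J+1}}\ \sum_{m\le N/p}u(p)u(m)f(T^{pm}y)+O_{f,u}(\mathcal L^{-1/2}).$$
The primes in $(P,2P]$, where $P=2^j$, contribute at most
$$\frac{\|u\|_\infty}{\mathcal LN}\sum_{m\le N/P}\Big|\sum_{p\in\mathcal P,\ p\le N/m}u(p)f(T^{pm}y)\Big|.$$

Cut the range of $m$ at the points $N/p$. On each resulting interval, the summand is a fixed continuous function evaluated along an orbit of $\prod_pT^p$. Uniformly in $y$, its averages are asymptotically at most its largest integral against an ergodic measure.

Each marginal of such a measure is a $T^p$-ergodic component of some $\nu_i$. Group the primes according to $i$. The contribution is then asymptotically at most
$$\frac{\|u\|_\infty^2}{\mathcal L}\,\frac{|\mathcal P|}P\sum_i\Gamma_P^{\nu_i}(f).$$
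Since $|\mathcal P|/P\ll1/j$, summing over $j$ and letting $J\to\infty$ proves Theorem C. ∎

## 8. Proof of Theorem A

The periodic case is immediate. Otherwise, by [6], the gaps between consecutive occurrences of any word of length $n$ are $\asymp n$. Fix an ergodic measure $\nu$. Every nonempty cylinder of length $n$ has measure $\gg1/n$.

Fix $y^*\in Y$ and a large integer $D$. Put $n_k=D^k$, and let $B_k$ be the set of points agreeing with $y^*$ on $[-n_k,n_k]$. Let $r(y)$ be the first return time to $B_k$. Partition $B_k$ according to the word $y_{[-n_k,\,r(y)+n_k]}$.

This gives nested clopen towers that fill $Y$ and separate points. They have heights $\asymp n_k$ and measures $\gg1$. Two consecutive visits to a base $B_{k,a}$ are recorded by a word of length $O(n_k)$. For large $D$, every such word occurs inside every $(k+1)$-tile. So (T1)–(T4) hold. Lemma 1(a) determines $\nu$, so $Y$ is uniquely ergodic.

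We check that eigenfunctions of finite order are continuous. Let $T\psi=e(1/d)\psi$ with $|\psi|=1$, and choose $k$ with $|\langle E_k\psi,\psi\rangle|\ge1/2$. For $g=E_k\psi$ and $\beta=1/d$, the maximum over $a$ of the left side in Lemma 1(b) is at least $1/2$ at every level. Hence $d$ divides every element of $\mathcal R_j$ for some $j$. By (T4), the time since the last visit to $B_{j,a}$, taken modulo $d$, gives a continuous eigenfunction with eigenvalue $e(1/d)$.

Now approximate $\mathbb E(f|\mathcal K_{\rm rat})$ in $L^2$ by a finite sum $f_0$ of continuous eigenfunctions of finite order. The sequences $f_0(T^ny)$ have a common period, so aperiodicity gives (1) for $f_0$. Apply Theorem C to $f-f_0$. ∎

## 9. Proof of Theorem B

We first show that $Y_\zeta$ satisfies the hypothesis of Theorem C.

Call a letter $c$ *bounded* if $|\zeta^n(c)|$ is bounded, and *growing* otherwise. Let $M_{bc}$ count the occurrences of $b$ in $\zeta(c)$, and divide the alphabet into strongly connected classes.

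We may replace $\zeta$ by a power $\zeta^t$, since each $\zeta^n(c)$ is a concatenation of boundedly many words $\zeta^{tn'}(c')$. We may therefore assume the following.

* Each diagonal block of $M$ is $(0)$, is $(1)$, or has all entries at least $2$.
* $\zeta^2(c)=\zeta(c)$ for bounded $c$.
* The maps sending a growing letter $c$ to the first, or last, growing letter of $\zeta(c)$ are idempotent.

**Dominant classes.** Call a class $\mathcal A$ *dominant* if its Perron eigenvalue $\lambda$ exceeds $1$ and exceeds the eigenvalues of all other classes reachable from it.

Let $\Lambda_n$ be the group generated by the letter-count vectors of the words $w$ such that $w$ begins with some $b\in\mathcal A$ and $wb$ occurs in $\zeta^n(c)$ for some $c\in\mathcal A$. These groups increase, so they stabilize. After passing to a further power, all $\Lambda_n$ equal $\Lambda_1$.

Let $v$ be the Perron vector of the block of $\mathcal A$. Construct a system by cutting and stacking, with towers of height $|\zeta^k(b)|$ and width $v_b\lambda^{-k}$ for $b\in\mathcal A$. Stack them according to $\zeta$, letting each letter $c\notin\mathcal A$ contribute $|\zeta^k(c)|$ spacer floors.

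The heights are $\asymp\lambda^k$, and the spacer mass decays geometrically. After normalization, this gives (T1)–(T3). Ergodicity follows from Lemma 1(a), whose proof does not use it. Return times to level-$k$ bases have the form $|\zeta^k(w)|$ with $w$ as above, so $\Lambda_n=\Lambda_1$ gives (T4).

Label the floors by the letters of $\zeta^k(b)$. This defines a factor measure $\nu_{\mathcal A}$ on the full shift. By Lemma 1(a), the empirical measures of $\zeta^k(b)$ converge to $\nu_{\mathcal A}$.

**Runs of bounded letters.** For growing $c$, write $\zeta(c)=w\,c'\cdots$ and $\zeta(c')=w'c'\cdots$, where $c'$ is growing and $w,w'$ consist of bounded letters. For $n\ge2$, the initial run of bounded letters of $\zeta^n(c)$ is $\zeta(w)\zeta(w')^{n-2}w'$. Final runs have a similar form.

Now trace two consecutive growing letters back to their last common ancestor. This shows that every run of bounded letters consists, up to $O(1)$ letters, of at most two periodic words with periods from a finite list.

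Let $\mathcal M$ be the finite set consisting of the corresponding periodic measures and the $\nu_{\mathcal A}$. Call a sequence of words *good* if its empirical measures approach the convex hull of $\mathcal M$. We have just shown that long runs of bounded letters are good.

**All long words are good.** Let $c$ be growing, and let $\lambda$ be the largest eigenvalue of a class reachable from $c$. The nonzero diagonal blocks are primitive, so the letter-count vector of $\zeta^n(c)$ is $n^d\lambda^n(v+o(1))$ for some $d$, where $v\ge0$, $v\ne0$ and $Mv=\lambda v$.

The support of $v$ is closed under reachability. A class in it has eigenvalue less than $\lambda$ if another class in the support leads to it, and has eigenvalue $\lambda$ otherwise.

Suppose $\lambda>1$. The proportion of $\zeta^k(\zeta^{n-k}(c))$ occupied by the blocks $\zeta^k(b)$ tends, as $n\to\infty$, to
$$\frac{v_b\,|\zeta^k(b)|}{\lambda^k\|v\|_1}.$$
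This tends to zero as $k\to\infty$ unless $b$ is in a dominant class. So $\zeta^n(c)$ is good.

Suppose $\lambda=1$. Every letter leads to a class with nonzero eigenvalue, so no class in the support leads to another. Thus $v$ is supported on letters with $\zeta(b)=b$. Growing letters then have frequency zero, and $\zeta^n(c)$ is again good.

Finally, fix a large $k$. Up to $O_k(1)$ letters, any subword of any $\zeta^n(c)$ consists of blocks $\zeta^k(b)$, with $b$ growing, separated by runs of bounded letters. Runs shorter than the square root of the shortest such block occupy a negligible proportion. Letting $k\to\infty$ shows that every sequence of subwords with lengths tending to infinity is good. Applying this to generic points shows that every ergodic measure on $Y_\zeta$ belongs to $\mathcal M$.

For a one-sided fixed point, pad it on the left with a new letter. Passing to the orbit closure adds only one further ergodic measure, supported on a fixed point. So Theorem C applies to this system too.

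**Conclusion.** Put $f_{d,H}=H^{-1}\sum_{0\le h<H}T^{-dh}f$. Uniformly in $y$,
$$\Big|\frac1N\sum_{n\le N}f_{d,H}(T^ny)u(n)\Big|\le\frac{\|f\|_\infty}N\sum_{n\le N}\Big|\frac1H\sum_{0\le h<H}u(n+dh)\Big|+o_{N\to\infty}(1).$$
By (2), this is small when $H$ is large. By the mean ergodic theorem, $\mathbb E(f-f_{d,H}|\mathcal K_{\rm rat})$ tends to zero in $L^2$ of each of the finitely many ergodic measures, as $H\to\infty$ and then $d\to\infty$ through factorials. Applying Theorem C to $f-f_{d,H}$ completes the proof. ∎
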